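\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Fluctuations at the condensation point]{Time-fractional fluctuations of the zero-range process at the condensation point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the equilibrium density fluctuations of the zero-range process with rates $1+b/n$, $1<b<3$, at and near the critical fugacity, where the compressibility diverges. The dynamical exponent is $4/(b-1)$ for mean-zero jumps in dimension $d\ge2$, and $2/(b-1)$ for jumps with a drift in dimension $d\ge3$. At the critical point, the increments of the density converge to the Gaussian solution of a time-fractional equation. The proof is based on an explicit approximate solution of the resolvent equation and needs no spectral gap.
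\end{abstract}

\maketitle

\section{Model and results}

This paper shows that the density of the condensing zero-range process, at its critical point, fluctuates according to the equation
\begin{equation}\label{eq:spde}
Y_t(\varphi)=M_t(\varphi)+\frac{1}{\Lambda\Gamma(\beta)}\int_0^t(t-s)^{\beta-1}(Y_s-W_s)(\cL\varphi)\,ds .
\end{equation}
Here $0<\beta<1$, $\cL$ is a diffusion or transport operator, $M$ is a conservative noise, and $W$ is white in space and a fractional Brownian motion in time.

The zero-range process with rates $1+b/n$ is the standard model of condensation \cite{Ev,GSS}. The classical theory of equilibrium fluctuations \cite{BR,KL} rests on the Boltzmann--Gibbs principle. It yields an Ornstein--Uhlenbeck process whose diffusion coefficient is inversely proportional to the compressibility. For $b\le3$ the compressibility is infinite at the critical point, and this theory gives neither the time scale nor the limit. The static picture at criticality is understood \cite{AGL1}. Rigorous work on the dynamics has dealt with the condensate \cite{BL,AGL2,BCL} and with subcritical hydrodynamics \cite{St}. The critical dynamics has been studied through mean-field theory, scaling hypotheses and simulations \cite{Go,PJ,CPJ}. In particular, \cite{CPJ} finds anomalous current fluctuations in one dimension for $2<b<3$. We know of no published limit theorem for the time-dependent density field in this regime.

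Fix $1<b<3$ and set $\alpha=b-1$, $\beta=\alpha/2$. Let $g(0)=0$, $g(n)>0$ for $n\ge1$, and
\[
g(n)=1+b/n+O(n^{-2}).
\]
Let $p\ge0$ be a function on $\Z^d\setminus\{0\}$ whose support is finite and generates $\Z^d$. The process $\eta(t)$ lives on $\T_N^d=(\Z/N\Z)^d$, and a particle moves from $x$ to $x+z$ at rate $g(\eta_x)p(z)$. For $0<\zeta\le1$, the product measure $\nu_\zeta$ with one-site weights proportional to $\zeta^n/(g(1)\cdots g(n))$ is invariant. At the critical fugacity $\zeta=1$ we have
\[
\nu_1(\eta_0=n)\sim c_*n^{-b},\qquad c_*>0 .
\]
When $b>2$, the mean of this law is the density above which a condensate forms.

Put $v=\sum_zp(z)z$ and $\Sigma=\sum_zp(z)\,z\otimes z$. We consider two cases:
\[
\begin{array}{llll}
\text{(M)}& v=0,\ d\ge2,\quad& \eps=N^{-2},\quad& \cL=\tfrac12\nabla\cdot\Sigma\nabla;\\[2pt]
\text{(D)}& v\ne0,\ d\ge3,& \eps=N^{-1},& \cL=v\cdot\nabla .
\end{array}
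\]
For $d\ge3$, let $1/\gamma$ be the expected total time spent at its starting point by the walk on $\Z^d$ with rates $p$. For $d=2$, let $\gamma=\pi\sqrt{\det\Sigma}/\log N$. Define $\ell$, $\delta$ and $T$ by
\begin{equation}\label{eq:scales}
\delta=c_*\ell^{-\alpha}=\eps/\gamma,\qquad T=\ell^2/\gamma .
\end{equation}
For a smooth function $\varphi$ on $\T^d=(\mathbb R/\Z)^d$, set
\[
Y^N_t(\varphi)=\frac{1}{\ell\sqrt{\delta N^d}}\sum_x\varphi(x/N)\big(\eta_x(tT)-\eta_x(0)\big).
\]
Write $\chi_k(y)=e^{2\pi ik\cdot y}$ and $\cL\chi_k=-\kappa_k\chi_k$ for $k\in\Z^d$. The constant $\Lambda$, the noises and the limiting fields are defined in Section \ref{sec:limit}.

\begin{theorem}\label{thm:critical}
Assume {\rm(M)} or {\rm(D)}, and let the initial law be $\nu_1$. Then $Y^N$ converges in distribution in $D([0,\infty),\mathcal D'(\T^d))$ to the unique solution of \eqref{eq:spde}. Moreover,
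\[
\lim_{N\to\infty}\E|Y^N_t(\chi_k)|^2=2\re\Big[\kappa_kt\,E_{\beta,2}\big(-\kappa_kt^\beta/\Lambda\big)\Big],
\]
where $E_{\beta,2}(y)=\sum_{n\ge0}y^n/\Gamma(\beta n+2)$ is the Mittag-Leffler function.
\end{theorem}

This is the case $\theta=0$ of a result that covers the whole critical window.

\begin{theorem}\label{thm:window}
Assume {\rm(M)} or {\rm(D)}. Fix $\theta\ge0$, and let the initial law be $\nu_\zeta$ with $\zeta=e^{-\theta/\ell}$. Then $Y^N$ converges in distribution in $D([0,\infty),\mathcal D'(\T^d))$ to the Gaussian field with memory $K_\theta$. The covariances of its Fourier modes converge as well.
\end{theorem}

Theorem \ref{thm:window} establishes dynamic scaling, in the sense of \cite{HH}, for this transition. Up to a constant, the time scale $T$ equals
\[
N^{4/\alpha}\ \ \text{(M, $d\ge3$)},\qquad N^{4/\alpha}(\log N)^{1-2/\alpha}\ \ \text{(M, $d=2$)},\qquad N^{2/\alpha}\ \ \text{(D)}.
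\]
The dynamical exponent of the density modes is therefore independent of $d$. In case (M), the usual finite-size argument would divide the mobility by the compressibility truncated at the largest cluster. It gives the exponent $2+d(3-b)/(b-1)$, which agrees with $4/\alpha$ only for $d=2$. Our theorems do not cover $d=1$, nor $d=2$ with a drift, and they make no claim about mixing times.

Time-fractional equations are known to arise from heavy-tailed quenched traps, both for one particle \cite{BC} and in hydrodynamic limits \cite{CFS}. The present model has no disorder, and its memory is stored in its own clusters. The scales \eqref{eq:scales} have the following interpretation. Clusters of size $\ell$ have density of order $\delta$. Each one exchanges particles with the bulk at rate $\gamma$ and is renewed in time $T$. The absorption rate $\gamma\delta$ balances the transport rate $\eps$. The limit is Gaussian because the number $\delta N^d$ of these clusters diverges.

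The proof uses the resolvent decomposition of Kipnis and Varadhan \cite{KV}. In our setting the boundary term of that decomposition survives in the limit, so the resolvent equation has to be solved to leading order. We do so by surrounding each cluster with a capacitary potential, an idea familiar from homogenization \cite{CM} and from the metastability of this model \cite{BL}. The errors are bounded in $H_{-1}$ by integration by parts instead of a spectral gap, a technique used for the second-order Boltzmann--Gibbs principle in \cite{GJS,JM}. Here the integration by parts is carried out on the rare large clusters.

Section \ref{sec:limit} describes the limit, and Section \ref{sec:gen} collects facts about the generator. The main estimate is proved in Section \ref{sec:res}. Tightness and convergence follow in Sections \ref{sec:tight} and \ref{sec:conv}. The appendix contains the random walk computations.

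\medskip
\noindent\textsc{Notations:} Expectations refer to $\nu_\zeta$ or to the stationary process, and $X^\circ=X-\E X$. The indicator of the site $x$ is $\one_x$. For functions on $\T^d_N$, $\langle a,a'\rangle=\sum_xa_x\overline{a'_x}$ and $(h*a)_y=\sum_xh(y-x)a_x$. We put
\[
\fn=\delta N^d,\qquad\cN=\eps N^d=\gamma\fn .
\]
Thus $\fn\to\infty$, and $Y^N$ is normalized by $(T\cN)^{-1/2}$. Constants $C$ may depend on $g$, $p$, $\theta$, the test function and the Laplace variable. The symbols $\lesssim$, $O$ and $o$ may also depend on the profiles $w,r$ of Lemma \ref{lem:profile}.

\section{The limiting equation}\label{sec:limit}

Let $\Pi(dm)=m^{-b}e^{-\theta m}dm$ on $(0,\infty)$, and write $(\cdot,\cdot)$ and $\|\cdot\|_\Pi$ for the scalar product and norm of $L^2(\Pi)$. For $\lambda>0$, define
\begin{equation}\label{eq:K}
K(\lambda)=K_\theta(\lambda)=\min\big\{\lambda\|w\|_\Pi^2+\|q\|_\Pi^2:\ w,q\in L^2(\Pi),\ w'+q=1\big\}.
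\end{equation}
The constraint, understood in the sense of distributions, defines a closed affine space that does not contain $0$. This space is not empty: since $1<b<3$, we may take a smooth $w$ equal to $m$ near $0$ and vanishing for large $m$. Hence $0<K(\lambda)<\infty$, and there is a unique minimizer $(w_\lambda,q_\lambda)$. By scaling,
\[
K_0(\lambda)=\Lambda\lambda^\beta,\qquad\Lambda:=K_0(1).
\]
For $r\in C_c^\infty(0,\infty)$, put $r^\sharp=(\theta+b/m)r-r'$.

\begin{lemma}\label{lem:profile}
For all $\lambda,\mu>0$,
\begin{equation}\label{eq:Kid}
(\lambda+\mu)(w_\lambda,w_\mu)+2(q_\lambda,q_\mu)=K(\lambda)+K(\mu).
\end{equation}
Given $\lambda,\sigma>0$, there are $r\in C_c^\infty(0,\infty)$ and a smooth $w$, equal to $m$ near $0$ and to $0$ for large $m$, such that, with $q=1-w'$,
\[
\|w-w_\lambda\|_\Pi+\|q-q_\lambda\|_\Pi+\|r-q_\lambda\|_\Pi+\|r^\sharp-\lambda w_\lambda\|_\Pi+\Big|\int r\,d\Pi-K(\lambda)\Big|\le\sigma .
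\]
\end{lemma}

\begin{proof}
The constraint says that $(w,r^\sharp)+(q,r)=\int r\,d\Pi$ for all $r\in C_c^\infty(0,\infty)$. By minimality, $(\lambda w_\lambda,q_\lambda)$ is orthogonal to the direction of the affine space. It is therefore the limit in $L^2(\Pi)^2$ of a sequence $(r_n^\sharp,r_n)$. Testing the constraint for $(w_\mu,q_\mu)$ against $r_n$ gives
\[
\lim_n\int r_n\,d\Pi=\lambda(w_\lambda,w_\mu)+(q_\lambda,q_\mu).
\]
The left side does not depend on $\mu$, and the right side equals $K(\lambda)$ for $\mu=\lambda$. This provides $r$, and \eqref{eq:Kid} follows by exchanging $\lambda$ and $\mu$.

To construct $w$, let $\Theta=m-w_\lambda$, so that $\Theta'=q_\lambda$. This function is continuous up to $0$ and square integrable near $0$, where $\Pi$ has infinite mass. Hence $\Theta(0)=0$, and the Cauchy--Schwarz inequality gives
\[
\Theta(m)^2\le Cm^{b+1}\int_0^mq_\lambda^2\,d\Pi,\qquad m\le1 .
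\]
Cutting $\Theta$ off smoothly on $[m_0,2m_0]$ thus changes $(w_\lambda,q_\lambda)$ by a vanishing amount as $m_0\to0$. Since $w_\lambda$ and $w_\lambda'$ are square integrable at infinity, we may also cut $w_\lambda$ off for large $m$. Mollification concludes the proof.
\end{proof}

For a process $Y$, write $\widehat Y_\lambda=\lambda\int_0^\infty e^{-\lambda t}Y_t\,dt$.

\begin{definition}
A Gaussian field with memory $K$ is a real, continuous, centered Gaussian process $Y$ in $\mathcal D'(\T^d)$, with variances growing at most polynomially in time, such that for $\lambda,\mu>0$ and $k,j\in\Z^d$,
\begin{equation}\label{eq:cov}
\E\Big[\widehat Y_\lambda(\chi_k)\overline{\widehat Y_\mu(\chi_j)}\Big]=\one_{\{k=j\}}\frac{\Phi_k(\lambda)+\overline{\Phi_k(\mu)}}{\lambda+\mu},\qquad\Phi_k=\frac{\kappa_kK}{\kappa_k+K}.
\end{equation}
\end{definition}

Its law is unique because the Laplace transform is injective. Existence will follow from the proof of Theorem \ref{thm:window}. Put $a_\lambda=K(\lambda)/(\kappa_k+K(\lambda))$ and $c_\lambda=1-a_\lambda$. Since $c_\lambda K(\lambda)=\kappa_ka_\lambda=\Phi_k(\lambda)$, we have
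\begin{equation}\label{eq:alg}
c_\lambda\overline{c_\mu}\,\big(K(\lambda)+K(\mu)\big)+2\re(\kappa_k)\,a_\lambda\overline{a_\mu}=\Phi_k(\lambda)+\overline{\Phi_k(\mu)}.
\end{equation}

The noises $M$ and $W$ in \eqref{eq:spde} are independent, real, centered Gaussian fields. Distinct Fourier modes are orthogonal, and
\begin{align*}
\E\big[M_t(\chi_k)\overline{M_s(\chi_k)}\big]&=2\re(\kappa_k)\,(t\wedge s),\\
\E\big[W_t(\chi_k)\overline{W_s(\chi_k)}\big]&=\frac{\Lambda}{\Gamma(2-\beta)}\big(t^{1-\beta}+s^{1-\beta}-|t-s|^{1-\beta}\big).
\end{align*}
In case (D), $M=0$. A solution of \eqref{eq:spde} is a continuous process that satisfies it for $\varphi=\chi_k$, $k\in\Z^d$.

\begin{lemma}\label{lem:spde}
A Gaussian field with memory $K_0$ has the law of the unique solution of \eqref{eq:spde}. For $s\le t$, its covariance is
\[
\E\big[Y_t(\chi_k)\overline{Y_s(\chi_k)}\big]=\Psi(t)+\overline{\Psi(s)}-\Psi(t-s),\qquad\Psi(t)=\kappa_kt\,E_{\beta,2}(-\kappa_kt^\beta/\Lambda).
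\]
\end{lemma}

\begin{proof}
Each mode of \eqref{eq:spde} is a linear Volterra equation with a locally integrable kernel. It has a unique continuous solution, which is Gaussian and grows at most exponentially in $L^2$. For large $\lambda$, the equation gives $\widehat Y_\lambda=a_\lambda\widehat M_\lambda+c_\lambda\widehat W_\lambda$ on the mode $k$. The covariances of $\widehat M$ and $\widehat W$ are $2\re(\kappa_k)/(\lambda+\mu)$ and $(K(\lambda)+K(\mu))/(\lambda+\mu)$. By \eqref{eq:alg}, this is \eqref{eq:cov} for large $\lambda,\mu$, which determines the law. Finally, termwise integration gives $\lambda^2\int_0^\infty e^{-\lambda t}\Psi(t)\,dt=\Phi_k(\lambda)$ for large $\lambda$. So the displayed covariance also has the transform \eqref{eq:cov}.
\end{proof}

Theorem \ref{thm:critical} is thus a consequence of Theorem \ref{thm:window}, to which the rest of the paper is devoted.

\section{Generator and invariant measure}\label{sec:gen}

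Let $\nabla_xf(\eta)=f(\eta+\one_x)-f(\eta)$, and regard $\nabla f$ as a random function on $\T^d_N$. The measure $\nu_\zeta$ satisfies $\E[g(\eta_x)f(\eta)]=\zeta\,\E[f(\eta+\one_x)]$. For a function $r$ of one occupation number, put
\[
r^*(n)=\zeta^{-1}g(n)r(n-1)-r(n),
\]
where the first term is $0$ for $n=0$. If $H$ does not depend on $\eta_x$, we obtain the integration by parts formula
\begin{equation}\label{eq:ibp}
\E[r(\eta_x)H\,\nabla_xf]=\E[r^*(\eta_x)Hf].
\end{equation}
In particular, $\E\,r^*(\eta_x)=0$.

Let $L$ be the generator. Since $g$ is bounded, $L$ and $\nabla_x$ are bounded operators on $L^2(\nu_\zeta)$. Let $(Aa)_x=\sum_zp(z)(a_x-a_{x+z})$. Removing the jumping particle gives
\[
-\E[\bar f\,LU]=\zeta\sum_x\E\big[\bar f(\eta+\one_x)\,(A\nabla U)_x\big].
\]
As $\sum_x(A\nabla U)_x=0$, this means that
\begin{equation}\label{eq:form}
-\E[\bar f\,LU]=\zeta\,\E\langle A\nabla U,\nabla f\rangle
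\end{equation}
whenever $f$ and $\nabla U$ are in $L^2$. The function $U$ itself need not be integrable.

For a random function $a=a(\eta)$ on $\T^d_N$, let $M_t[a]$ be the following martingale. It is the compensated sum, over the jumps $x\to y$ made before time $tT$, of $(a_y-a_x)(\eta-\one_x)$, where $\eta$ is the configuration just before the jump. Then $M[\nabla U]$ is the Dynkin martingale of $U$, and
\begin{equation}\label{eq:qv}
\E|M_t[a]|^2=2\zeta\,tT\,\E D(a),\qquad D(a,a')=\tfrac12\sum_{x,z}p(z)(a_{x+z}-a_x)\overline{(a'_{x+z}-a'_x)},
\end{equation}
with $D(a)=D(a,a)=\re\langle Aa,a\rangle$.

The symbol of $A$ is $\hat A(\xi)=\sum_zp(z)(1-e^{i\xi\cdot z})$. It satisfies
\[
|\hat A(\xi)|^2\le C|\xi|^2\le C'\re\hat A(\xi)\quad\text{on }(-\pi,\pi]^d,\qquad\eps^{-1}\hat A(2\pi k/N)\to\kappa_k .
\]
Let $\hat a(\xi)=\sum_xa_xe^{-i\xi\cdot x}$ for $\xi\in(2\pi/N)\Z^d\cap(-\pi,\pi]^d$, and define the seminorm
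\[
\|a\|_*^2=N^{-d}\sum_{\xi\ne0}\frac{|\hat a(\xi)|^2}{\re\hat A(\xi)}.
\]
By Parseval's identity, $|\langle a,a'\rangle|\le\|a\|_*D(a')^{1/2}$ whenever $\sum_xa_x=0$. Furthermore,
\begin{equation}\label{eq:norms}
\|Aa\|_*^2+D(a)\le C\|a\|_2^2,\qquad\|a\|_*^2\le CN^2\|a\|_2^2,\qquad\|\one_0\|_*^2\le C/\gamma .
\end{equation}

We will need the moments of one occupation number. If $f$ is continuous and $|f(m)|\lesssim1\wedge m^2$, a Riemann sum gives
\begin{equation}\label{eq:mom}
\E f(\eta_0/\ell)=\delta\Big(\int f\,d\Pi+o(1)\Big).
\end{equation}
If $|f(m)|\lesssim1\wedge m$, then $\E f(\eta_0/\ell)=o(\delta^{1/2})$. Indeed, the range $m\le m_0$ contributes $\lesssim\delta^{1/2}m_0^{(3-b)/2}$ by Cauchy--Schwarz, and the rest is $O(\delta)$ for fixed $m_0$. Consequently, for two continuous functions of the latter kind,
\begin{equation}\label{eq:mom2}
\operatorname{Cov}\big(f_1(\eta_0/\ell),f_2(\eta_0/\ell)\big)=\delta\big((f_1,f_2)+o(1)\big).
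\end{equation}

Finally, set $R=\eps^{-1}(\log N)^{-2}$. Let $h(x)$ be the probability that the walk with generator $-A$, started at $x$, visits $0$ before an independent exponential time of mean $R$. Then $0\le h\le1=h(0)$ and, for some $\gamma'>0$,
\begin{equation}\label{eq:h}
Ah=\gamma'\one_0-R^{-1}h,\qquad\hat h=\frac{\gamma'}{R^{-1}+\hat A},\qquad\|h\|_2^2\le\|h\|_1=\gamma'R .
\end{equation}
The next lemma is proved in the appendix.

\begin{lemma}\label{lem:walk}
We have $\gamma'/\gamma\to1$, $D(h)/\gamma\to1$ and $R^{-2}\|h\|_*^2=o(\gamma)$.
\end{lemma}

In particular,
\begin{equation}\label{eq:dilute}
\delta\|h\|_2^2\le\delta\|h\|_1\le C(\log N)^{-2}=o(\gamma).
\end{equation}

\section{The resolvent equation}\label{sec:res}

We first show how to integrate by parts on clusters while conserving mass. Write $r_x=r(\eta_x)$ and $r_x^*=r^*(\eta_x)$.

\begin{lemma}\label{lem:flow}
Let $r$ and $r^*$ vanish outside a set of occupation numbers of probability $\varrho$. Suppose that $|r|\lesssim1$, $|r^*|\lesssim1/\ell'$, $\E r_0\gtrsim\varrho$ and $N^d\varrho\gtrsim1$. Let $\psi$ be deterministic, with $|\psi_x|\lesssim1$ and $\sum_x\psi_x=0$. Then there are a random function $s$ with $\sum_xs_x=0$ and a random variable $Z$ such that $\E\langle s,\nabla f\rangle=\E[Z\bar f]$ for all $f\in L^2$, and
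\[
\E\|s-\psi r\|_*^2\lesssim\varrho N^2+\frac1\gamma,\qquad\E\Big|Z-\sum_x\psi_xr_x^*\Big|^2\lesssim\frac1{\ell'^2}.
\]
\end{lemma}

\begin{proof}
Let $P=\sum_yr_y$ and $Q=\sum_y\psi_yr_y$, and define
\[
H_x=\frac{\psi_xP-Q}{\E P}=\frac1{\E P}\sum_{y\ne x}(\psi_x-\psi_y)r_y,\qquad s_x=r_xH_x,\qquad Z=\sum_xr_x^*H_x .
\]
The sum of $s$ vanishes by antisymmetry. Since $H_x$ does not depend on $\eta_x$, the identity for $Z$ is \eqref{eq:ibp}. Moreover,
\[
H_x-\psi_x=\psi_x\frac{P^\circ}{\E P}-\frac{Q}{\E P},\qquad\E Q=0 .
\]
For independent centered real variables $X_x$ and vectors $v_x$ in a Hilbert space,
\begin{equation}\label{eq:four}
\E\Big\|\sum_xX_xv_x\Big\|^4\le3\Big(\sum_x\E X_x^2\,\|v_x\|^2\Big)^2+\sum_x\E X_x^4\,\|v_x\|^4 .
\end{equation}
With $n=N^d\varrho$, this inequality and \eqref{eq:norms} give
\begin{gather*}
\E|P^\circ/\E P|^4+\E|Q/\E P|^4\lesssim n^{-2},\\
\E\|\psi r\|_*^4+\E\|r\|_*^4\lesssim\big(\varrho^2N^{d+2}+n/\gamma\big)^2,\\
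\E\Big|\sum_x\psi_xr_x^*\Big|^4+\E\Big|\sum_xr_x^*\Big|^4\lesssim(n/\ell'^2)^2 .
\end{gather*}
Both estimates now follow from the Cauchy--Schwarz inequality.
\end{proof}

Fix $k\ne0$ and $\lambda>0$. Let $\varphi_x=\chi_k(x/N)$, $\xi=2\pi k/N$ and $F=\sum_x\varphi_x\eta_x$. The function $LF=-\sum_xg(\eta_x)(A\varphi)_x$ is bounded. Let $u\in L^2$ be the solution of
\begin{equation}\label{eq:res}
(\lambda/T-L)u=LF .
\end{equation}
We approximate $u$ in the norm
\[
\tn{f}^2=\cN^{-1}\big(T^{-1}\E|f|^2+\E D(\nabla f)\big).
\]

Take $w$ and $r$ from Lemma \ref{lem:profile}, with $\sigma<K(\lambda)$, so that $K_r:=\int r\,d\Pi>0$. Define
\[
w_x=\ell\,w(\eta_x/\ell),\qquad q_x=1-\nabla_xw_x,\qquad r_x=r(\eta_x/\ell).
\]
There is $m_0>0$ such that $q_x$, $\nabla_xq_x$, $r_x$ and $r_x^*$ vanish unless $\eta_x\ge m_0\ell$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
|q_x-q(\eta_x/\ell)|+|\nabla_xq_x|+|\ell r_x^*-r^\sharp(\eta_x/\ell)|\lesssim\ell^{-1}\one_{\{\eta_x\ge m_0\ell\}} .
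\end{equation}
Our approximate solution is
\[
\tilde u=c\Big(-\sum_x\varphi_xw_x+J\Big),\qquad J=\sum_{x\ne y}\varphi_xq_x\,h(y-x)\,w_y^\circ .
\]
The constant $c$, and a second constant $a$, are determined by
\begin{equation}\label{eq:ac}
a=1-c+c\,\hat h(\xi)\,\E q_0,\qquad a\hat A(\xi)=c\gamma'\,\E r_0 .
\end{equation}
By \eqref{eq:dilute}, $\hat h(\xi)\E q_0\to0$. By \eqref{eq:mom}, $\gamma'\E r_0/\eps\to K_r$. Since $\re\kappa_k\ge0$, the system \eqref{eq:ac} has a unique solution for large $N$, and
\begin{equation}\label{eq:aclim}
c\to\frac{\kappa_k}{\kappa_k+K_r},\qquad a\to\frac{K_r}{\kappa_k+K_r}.
\end{equation}
Both limits have modulus at most $1$. Put
\[
B=a\varphi+c\,h*(\varphi q^\circ).
\]

\begin{lemma}\label{lem:corr}
We have $\E|J|^2=o(T\cN)$, and $\nabla(F+\tilde u)=B+ce$ with $\E\|e\|_2^2=o(\cN)$.
\end{lemma}

\begin{proof}
Write $q_x=\E q_0+q_x^\circ$ in $J$. Independence gives
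\[
\E|J|^2\lesssim N^d\delta\ell^2\big(\delta^2\|h\|_1^2+\delta\|h\|_2^2\big),
\]
which is $o(\fn\ell^2)=o(T\cN)$ by \eqref{eq:dilute}. Using $\nabla_yw_y=1-q_y$ and $h(0)=1$, we find
\[
\nabla(F+\tilde u)=(1-c)\varphi+c\,h*(\varphi q)+ce,
\]
where
\[
e_y=\varphi_y(\nabla_yq_y)\sum_{x\ne y}h(x-y)w_x^\circ-q_y\sum_{x\ne y}\varphi_xq_xh(y-x).
\]
The first equation in \eqref{eq:ac} shows that $(1-c)\varphi+c\,h*(\varphi q)=B$. In each term of $e_y$ the two factors are independent. By \eqref{eq:taylor} and \eqref{eq:dilute},
\[
\E|e_y|^2\lesssim\delta\ell^{-2}\cdot\delta\ell^2\|h\|_2^2+\delta\big(\delta\|h\|_2^2+\delta^2\|h\|_1^2\big)=o(\delta\gamma).
\]
It remains to sum over $y$.
\end{proof}

\begin{proposition}\label{prop:res}
We have $\limsup_N\tn{u-\tilde u}\le C\sigma$.
\end{proposition}

\begin{proof}
For $f\in L^2$, consider the residual
\[
\cR(f)=\frac\lambda T\,\E[\tilde u\bar f]+\zeta\,\E\langle A\nabla(F+\tilde u),\nabla f\rangle .
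\]
By \eqref{eq:form} and \eqref{eq:res}, the same expression with $u$ in place of $\tilde u$ vanishes. Hence
\[
\re\cR(\tilde u-u)\ge(\lambda\wedge\zeta)\,\cN\,\tn{\tilde u-u}^2,
\]
and it suffices to prove that
\begin{equation}\label{eq:resid}
|\cR(f)|\le(C\sigma+o(1))\,\cN\,\tn f
\end{equation}
uniformly in $f$.

Apply Lemma \ref{lem:flow} with $\psi=\varphi$, $\ell'=\ell$ and $\varrho\asymp\delta$. By Lemma \ref{lem:corr}, \eqref{eq:h} and the second equation in \eqref{eq:ac},
\[
A\nabla(F+\tilde u)=c\gamma's+c\,\Xi,
\]
where
\[
\Xi=\gamma'\varphi(q-r)^\circ-R^{-1}h*(\varphi q^\circ)-\gamma'(s-\varphi r)+Ae .
\]
The function $c\,\Xi$ has zero sum, because $A\nabla(F+\tilde u)$ and $s$ do. We estimate the four terms of $\Xi$ in turn, using \eqref{eq:norms}, \eqref{eq:mom} and Lemmas \ref{lem:walk}, \ref{lem:flow} and \ref{lem:corr}:
\begin{align*}
\E\|\gamma'\varphi(q-r)^\circ\|_*^2&=\gamma'^2N^d\Var(q_0-r_0)\|\one_0\|_*^2\le(C\sigma^2+o(1))\cN,\\
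\E\|R^{-1}h*(\varphi q^\circ)\|_*^2&=N^d\Var(q_0)R^{-2}\|h\|_*^2=o(\cN),\\
\E\|\gamma'(s-\varphi r)\|_*^2&\lesssim\gamma^2\delta N^2+\gamma=\cN\big(\gamma N^{2-d}+\fn^{-1}\big)=o(\cN),\\
\E\|Ae\|_*^2&=o(\cN).
\end{align*}
In the third line, $\gamma N^{2-d}\to0$ under (M) and under (D). Thus the contribution of $\Xi$ to $\cR(f)$ satisfies \eqref{eq:resid}.

The rest of $\cR(f)$ equals $\E[V\bar f]$, where $V=\lambda\tilde u/T+\zeta c\gamma'Z$. Since $T=\ell^2/\gamma$,
\[
V=\frac{c\gamma}{\ell}\sum_x\varphi_x\Big(\frac{\zeta\gamma'}{\gamma}\,\ell r_x^*-\lambda w(\eta_x/\ell)\Big)+\frac{c\lambda}{T}J+\zeta c\gamma'\Big(Z-\sum_x\varphi_xr_x^*\Big).
\]
The first sum is centered because $\sum_x\varphi_x=0$. By \eqref{eq:mom2}, \eqref{eq:taylor} and Lemmas \ref{lem:flow} and \ref{lem:corr},
\[
T\,\E|V|^2\le C\cN\big(\|r^\sharp-\lambda w\|_\Pi^2+o(1)\big)+o(\cN)+O(\gamma)\le(C\sigma^2+o(1))\cN .
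\]
As $\E|f|^2\le T\cN\tn f^2$, this proves \eqref{eq:resid}.
\end{proof}

\section{Tightness}\label{sec:tight}

By Mitoma's theorem \cite{Mi}, it is enough to prove that $Y^N(\varphi)$ is tight for each smooth real $\varphi$. Write $\varphi_x=\varphi(x/N)$ and $\psi=\eps^{-1}A\varphi$. Then $\psi$ is bounded uniformly in $N$ and has zero sum. We decompose
\[
Y_t^N(\varphi)=(T\cN)^{-1/2}M_t[\varphi]+I_t,\qquad I_t=(T\cN)^{-1/2}\int_0^{tT}V(\eta(s))\,ds,
\]
with $V=-\eps\sum_x\psi_x(g(\eta_x)-\zeta)$.

\subsection{Martingale term}
The jumps of $(T\cN)^{-1/2}M[\varphi]$ tend to zero uniformly. Its predictable bracket is Lipschitz in time, with constant at most $CN^{d-2}/\cN\le C$. This term is therefore tight, with continuous limit points.

\subsection{Drift term}
Here we use Lemma \ref{lem:flow} on the smaller clusters that are renewed in time $tT$.

\begin{lemma}\label{lem:drift}
For $0<t\le1$, we have $\E I_t^2\le Ct^{1+\beta}$.
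\end{lemma}

\begin{proof}
Let $\tau=tT$ and $\ell'=\ell\sqrt t$, and fix a large constant $\ell_0$. If $\ell'\le\ell_0$, the bound $\E V^2\le C\eps^2N^d$ gives
\[
\E I_t^2\le Ct^2T\eps\le Ct^2\ell^{2-\alpha}=Ct^{1+\beta}\ell'^{\,2-\alpha},
\]
which is enough.

Suppose that $\ell'>\ell_0$. Let $f=(\tau^{-1}-L)^{-1}V$ and
\[
\mathcal E=\E[Vf]=\tau^{-1}\E f^2+\zeta\,\E D(\nabla f).
\]
Dynkin's formula gives
\[
\int_0^\tau V(\eta(s))\,ds=\tau^{-1}\int_0^\tau f(\eta(s))\,ds+f(\eta(0))-f(\eta(\tau))+M_t[\nabla f].
\]
Hence $\E I_t^2\le C\tau\mathcal E/(T\cN)=Ct\,\mathcal E/\cN$.

Apply Lemma \ref{lem:flow} with $r(n)=r_1(n/\ell')$, for a fixed nonzero bump function $r_1\ge0$ supported in $(1,2)$. Here $\varrho\asymp\ell'^{-\alpha}\asymp\delta t^{-\beta}$, and all constants are uniform in $t$ and $N$. Since $N^2\le N^d$ and $N^d\varrho\gtrsim1$,
\[
\E\Big\|\psi-\frac{s}{\E r_0}\Big\|_*^2\le\frac{CN^d}{\gamma\varrho},\qquad\tau\,\E\Big(\frac{Z}{\E r_0}\Big)^2\le\frac{C\tau N^d}{\varrho\,\ell'^2}=\frac{CN^d}{\gamma\varrho}.
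\]
Integrating by parts twice,
\[
\mathcal E=-\eps\zeta\,\E\langle\psi,\nabla f\rangle=-\eps\zeta\Big(\E\Big\langle\psi-\frac s{\E r_0},\nabla f\Big\rangle+\frac{\E[Zf]}{\E r_0}\Big)\le C\eps\Big(\frac{N^d}{\gamma\varrho}\Big)^{1/2}\mathcal E^{1/2}.
\]
Thus $\mathcal E\le C\eps^2N^dt^\beta/(\gamma\delta)=C\cN t^\beta$, as required.
\end{proof}

Stationarity and Kolmogorov's criterion show that $I$ is tight in the space of continuous paths. So $Y^N$ is tight and its limit points are continuous. We have also proved that
\begin{equation}\label{eq:modulus}
\E|Y^N_t(\varphi)-Y^N_s(\varphi)|^2\le C\big(|t-s|+|t-s|^2\big).
\end{equation}

\section{Convergence}\label{sec:conv}

We identify the limit through its Laplace transform. The mode $k=0$ vanishes by conservation of mass, so let $k\ne0$. With the notation of Section \ref{sec:res}, we have $L(F+u)=\lambda u/T$. In macroscopic time, this gives
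\[
e^{-\lambda t}dF=-d(e^{-\lambda t}u)+e^{-\lambda t}dM_t[\nabla(F+u)].
\]
Therefore
\[
\widehat Y^N_\lambda(\chi_k)=(T\cN)^{-1/2}\Big(u(\eta(0))+\int_0^\infty e^{-\lambda t}\,dM_t[\nabla(F+u)]\Big).
\]
By Proposition \ref{prop:res}, Lemma \ref{lem:corr}, \eqref{eq:qv} and \eqref{eq:norms}, we may replace $u$ by $-c\sum_x\varphi_xw_x$ and $\nabla(F+u)$ by $B$. The error in $L^2$ is at most $C\sigma+o(1)$.

It is convenient to replace $M[B]$ by the martingale $\widetilde M$ whose jumps are $(B_y-B_x)(\eta)$ instead of $(B_y-B_x)(\eta-\one_x)$. By \eqref{eq:taylor}, the two jumps differ by $\lesssim\ell^{-1}\one_{\{\eta_x\ge m_0\ell\}}$. The variance of the difference per unit time is $\lesssim TN^d\delta\ell^{-2}=o(T\cN)$. Thus $\widehat Y^N_\lambda(\chi_k)$ is within $C\sigma+o(1)$, in $L^2$, of $S+G$, where
\begin{equation}\label{eq:SG}
S=-\frac{c}{\sqrt{T\cN}}\sum_x\varphi_xw_x^\circ(\eta(0)),\qquad G=\frac1{\sqrt{T\cN}}\int_0^\infty e^{-\lambda t}\,d\widetilde M_t .
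\end{equation}

Fix $\sigma$ and finitely many pairs $(k,\lambda)$. We choose the profiles according to $\lambda$ only, so that changing $k$ to $-k$ conjugates $S$ and $G$. Hermitian covariances then determine all real covariances. Below, the objects attached to a second pair $(j,\mu)$ carry a dot. In limiting formulas, $a$ and $c$ denote the limits \eqref{eq:aclim}.

\subsection{Static term}
The variable $S$ is a sum of independent centered terms of size $\lesssim\fn^{-1/2}$. By \eqref{eq:mom2},
\begin{equation}\label{eq:static}
\E\big[S\overline{\dot S}\big]\to\one_{\{k=j\}}\,c\,\overline{\dot c}\,(w,\dot w).
\end{equation}
By Lindeberg's theorem, the variables $S$ are jointly asymptotically Gaussian.

\subsection{Martingale term}
The predictable bracket of $\widetilde M$ with the conjugate of its dotted version has derivative $T\cQ(\eta(tT))$, where
\[
\cQ=\sum_{x,z}p(z)g(\eta_x)(B_{x+z}-B_x)\overline{(\dot B_{x+z}-\dot B_x)}.
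\]

\begin{lemma}\label{lem:bracket}
We have
\begin{equation}\label{eq:jumps}
\sum_{x,z}p(z)\,\E|B_{x+z}-B_x|^4\lesssim\cN^2/\fn,
\end{equation}
and, in $L^1$,
\[
\cQ/\cN\to\one_{\{k=j\}}\Big(2\re(\kappa_k)\,a\overline{\dot a}+2c\,\overline{\dot c}\,(q,\dot q)\Big).
\]
\end{lemma}

\begin{proof}
For $z$ in the support of $p$, we have $\sum_y|h(y+z)-h(y)|^2\le CD(h)\le C\gamma$. Hence \eqref{eq:four} gives
\[
\E|B_{x+z}-B_x|^4\lesssim N^{-4}+\delta^2\gamma^2+\delta\gamma^2\lesssim\eps\gamma .
\]
Summing proves \eqref{eq:jumps}, since $\cN\gamma=\cN^2/\fn$.

Next consider $\cQ_0=2D(B,\dot B)$, which is $\cQ$ with $g$ replaced by $1$. By independence,
\[
\E\cQ_0=2\cdot\one_{\{k=j\}}N^d\Big(a\overline{\dot a}\,\re\hat A(\xi)+c\,\overline{\dot c}\,\operatorname{Cov}(q_0,\dot q_0)D(h)\Big).
\]
By \eqref{eq:mom2}, \eqref{eq:taylor} and Lemma \ref{lem:walk}, $\E\cQ_0/\cN$ has the stated limit. In the same way, $\E D(B)\lesssim\cN$.

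The variable $\cQ_0$ is a polynomial of degree two in the $q_x^\circ$ and $\dot q_x^\circ$. Put $\Gamma_h(x)=D(h,h(\cdot-x))$. The linear coefficients are $\lesssim\gamma$, because $|\hat h|\re\hat A\le\gamma'$ by \eqref{eq:h}. The diagonal coefficients are $\lesssim D(h)\lesssim\gamma$. For the off-diagonal ones,
\[
\sum_x|\Gamma_h(x)|^2\le D(h)\max\big(|\hat h|^2\re\hat A\big)\lesssim\gamma^3R .
\]
Therefore
\[
\Var\cQ_0\lesssim N^d\delta\gamma^2+N^d\delta^2\gamma^3R=\cN\gamma(1+\eps R)=o(\cN^2).
\]

Finally, condition on the variables $\eta_x\one_{\{\eta_x\ge m_0\ell\}}$, with a common $m_0$ for the two profiles. They determine $B$ and $\dot B$. Given them, the $g(\eta_x)$ are independent and bounded. Their conditional means are $1+O(1/\ell)$ at the sites with $\eta_x\ge m_0\ell$, and $\zeta+O(\delta)$ at the other sites. It follows from $\E D(B)+\E D(\dot B)\lesssim\cN$ and \eqref{eq:jumps} that
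\[
\E|\cQ-\cQ_0|\lesssim o(\cN)+\cN\fn^{-1/2}=o(\cN).\qedhere
\]
\end{proof}

We use the martingale central limit theorem \cite[Theorem 7.1.4]{EK}. It states that square integrable vector martingales started at $0$ converge to a Gaussian martingale under two conditions. Their continuous predictable brackets must converge in probability to a deterministic continuous function, and their largest squared jump on each compact interval must tend to $0$ in $L^1$.

Consider the martingales $(T\cN)^{-1/2}\int_0^te^{-\lambda s}d\widetilde M_s$. Their brackets converge in $L^1$ by stationarity and Lemma \ref{lem:bracket}. By \eqref{eq:jumps}, the expected sum of the fourth powers of their jumps is $\lesssim1/(T\fn)\to0$. Both conditions thus also hold, in probability, conditionally on $\eta(0)$. The tails $t\to\infty$ are uniformly small in $L^2$. Hence the variables $G$ are jointly asymptotically Gaussian and asymptotically independent of the variables $S$, with
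\begin{equation}\label{eq:dynamic}
\E\big[G\overline{\dot G}\big]\to\one_{\{k=j\}}\frac{2\re(\kappa_k)\,a\overline{\dot a}+2c\,\overline{\dot c}\,(q,\dot q)}{\lambda+\mu}.
\end{equation}

\subsection{Identification of the limit}
The variables $S$ and $G$ are orthogonal. Add \eqref{eq:static} and \eqref{eq:dynamic}, and let $\sigma\to0$. Then $(w,q,a,c)\to(w_\lambda,q_\lambda,a_\lambda,c_\lambda)$. By \eqref{eq:Kid}, the covariance tends to
\[
\one_{\{k=j\}}\frac{c_\lambda\overline{c_\mu}\,(K(\lambda)+K(\mu))+2\re(\kappa_k)\,a_\lambda\overline{a_\mu}}{\lambda+\mu},
\]
which is \eqref{eq:cov} by \eqref{eq:alg}. Since the error in \eqref{eq:SG} is at most $C\sigma+o(1)$ in $L^2$, the variables $\widehat Y^N_\lambda(\chi_k)$ converge jointly in law, together with their second moments, to a centered Gaussian family with covariance \eqref{eq:cov}.

Let $Y$ be a limit point of $Y^N$. The bound \eqref{eq:modulus} passes to $Y$ and controls the tails of the Laplace integrals uniformly in $N$. Thus the variables $\widehat Y_\lambda(\chi_k)$ form this Gaussian family. By Laplace inversion, $Y$ is Gaussian, and it is the Gaussian field with memory $K_\theta$. This proves convergence in distribution.

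By \eqref{eq:modulus}, the covariance functions of the modes of $Y^N$ are locally equicontinuous and polynomially bounded. Each of their limit points has the transform \eqref{eq:cov}, so they converge to the covariances of $Y$. This completes the proof of Theorem \ref{thm:window}. \qed

\appendix
\section{Random walk estimates}

\begin{proof}[Proof of Lemma \ref{lem:walk}]
The normalization $h(0)=1$ and \eqref{eq:h} give
\[
\frac1{\gamma'}=N^{-d}\sum_\xi\frac1{R^{-1}+\hat A(\xi)}.
\]
The term $\xi=0$ equals $R/N^d\to0$, and the other summands are at most $C|\xi|^{-2}$ in modulus. For $d\ge3$, the sum therefore converges to $(2\pi)^{-d}\int d\xi/\hat A(\xi)=1/\gamma$. For $d=2$, the frequencies $|\xi|\le R^{-1/2}$ contribute $O(1)$. At the other frequencies, $v=0$ gives
\[
\frac1{R^{-1}+\hat A(\xi)}=\frac{2}{\xi\cdot\Sigma\xi}+O\big(|\xi|^{-1}+R^{-1}|\xi|^{-4}\big).
\]
Hence $1/\gamma'=\log\sqrt R/(\pi\sqrt{\det\Sigma})+O(1)$. In both cases $\gamma'/\gamma\to1$.

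Let
\[
\omega=N^{-d}\sum_{\xi\ne0}\frac1{(1+R|\xi|^2)|\xi|^2}.
\]
For $d\ge3$ we have $\omega\to0$, since $R\to\infty$. For $d=2$ we have $\omega\le C(1+\log(N^2/R))=O(\log\log N)$. Thus $\omega=o(1/\gamma)$. Since $|1+R\hat A(\xi)|\ge(1+R|\xi|^2)/C$, the formula for $\hat h$ yields
\[
R^{-2}\|h\|_*^2\le C\gamma^2\omega=o(\gamma),\qquad R^{-1}\|h\|_2^2\le C\gamma^2(RN^{-d}+\omega)=o(\gamma).
\]
Finally, $D(h)=\langle Ah,h\rangle=\gamma'-R^{-1}\|h\|_2^2$.
\end{proof}

\end{document}
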